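\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\PHP}{\mathrm{PHP}}
\DeclareMathOperator{\conv}{conv}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\title{Complexity of branch-and-cut with semidefinite and multi-row cutting planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove exponential lower bounds for branch-and-cut on 0/1 programs with almost no restriction on the cuts. We only ask that each cut follow from polynomially many of the current inequalities. This covers the semidefinite cuts of Lov\'asz and Schrijver, Lasserre cuts of any fixed degree, and all cuts valid for a corner polyhedron. Random CNF formulas of width $\Theta(\log n)$ require proofs of size $2^{\Omega(n)}$, even with branching on arbitrary split disjunctions. This is optimal up to the constant in the exponent. In particular, the dag-like proof system $\mathrm{LS}_+$ is not polynomially bounded. For semidefinite cuts of fixed degree we also obtain an exponential bound on an explicit formula, the bit pigeonhole principle. Branching is removed by rotating proofs off faces, and the remaining proof is analyzed with Helly's theorem and bottleneck counting.
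\end{abstract}

\section{Introduction}

Our subject is the cost of proving that a problem of the form
\begin{equation}\label{eq:problem}
\text{find } x\in\{0,1\}^n \text{ satisfying every inequality in } \I
\end{equation}
has no solution. Here $\I$ is a finite system of linear inequalities, called \emph{rows}, which always includes $0\le x\le 1$. Proving a bound on a linear objective is a task of the same kind, with one extra row. A CNF formula gives an instance of~\eqref{eq:problem} in which each clause says that its literals sum to at least $1$. Logarithms are to base $2$.

\paragraph{Branch-and-cut proofs.} A \emph{family of cuts} assigns to every system some inequalities that hold at all of its 0/1 solutions.

\begin{definition}\label{def:BC}
A \emph{branch-and-cut (BC) refutation} of $\I$ is a rooted tree in which each node $v$ carries a system $\I_v$. The root carries $\I$, and every node is of one of three types.
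\begin{enumerate}
\item A \emph{cutting node} has one child, which carries $\I_v$ together with a cut for $\I_v$.
\item A \emph{branching node} has two children, which carry $\I_v\cup\{\ell_1\}$ and $\I_v\cup\{\ell_2\}$. Here $\ell_1,\ell_2$ are linear inequalities, and every 0/1 point satisfies at least one of them.
\item At a \emph{leaf}, the false inequality $0\ge1$ is a cut for $\I_v$.
\end{enumerate}
The \emph{size} is the number of nodes. Coefficients are arbitrary real numbers.
\end{definition}

Branching on any split disjunction is allowed. A refutation without branching nodes is a \emph{cutting plane proof}. Such a proof is \emph{dag-like}: a cut is paid for once and can then be used any number of times. In a \emph{tree-like} proof it must be derived again for each use.

\paragraph{Semidefinite and multi-row cuts.} The following definition contains the usual lift-and-project hierarchies. For $x\in\{0,1\}^n$, let $\Phi_d(x)$ be the vector of all multilinear monomials of degree at most $d$, evaluated at $x$.

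\begin{definition}\label{def:degree}
The \emph{degree-$d$ relaxation} of $\I$ is
\[
M_d(\I)=\bigcap_{\J\subseteq\I,\ |\J|\le d}\conv\{\Phi_d(x): x\in\{0,1\}^n \text{ satisfies } \J\}.
\]
A \emph{degree-$d$ cut} is an inequality valid for the projection of $M_d(\I)$ onto the coordinates $x_1,\dots,x_n$.
\end{definition}

\begin{example}\label{ex:LS}
Let $f$ be a polynomial of degree at most $d$ that is nonnegative at all 0/1 points satisfying some set of at most $d$ rows. Then the linearization of $f$ is nonnegative on $M_d(\I)$. The operator $N_+$ of Lov\'asz and Schrijver~\cite{LS} imposes only constraints of this kind with $d=2$: products of a row with $x_i$ or $1-x_i$, and squares of affine functions. So every $N_+$ cut is a degree-$2$ cut. Likewise, cuts from Sherali--Adams~\cite{SA} or Lasserre~\cite{Las} relaxations with moments of degree at most $d$ are degree-$d$ cuts.
\end{example}

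\begin{definition}\label{def:arity}
Let $W\subseteq\{0,1\}^n$. A cut for $\I$ has \emph{arity at most $r$ on $W$} if one can select at most $r$ rows of $\I$ so that every point of $W$ satisfying them also satisfies the cut. When $W=\{0,1\}^n$ we just speak of its \emph{arity}.
\end{definition}

Nothing is assumed about how the cut is found or verified. For example, any inequality valid for the integer points of a basis cone has arity at most $n$. This includes the corner and intersection cuts obtained from a simplex tableau.

Pudl\'ak~\cite{P97} proved an exponential lower bound for Chv\'atal--Gomory cuts. Dash proved such bounds for variable branching with the weakest matrix cuts, $N_0$~\cite{D05}, and for split cuts~\cite{D10}. Gl\"aser and Pfetsch~\cite{GP} proved one for branching on general split disjunctions. Random formulas of logarithmic width were shown to be hard for cutting planes in~\cite{FPPR,HP17,Sok}, and for general branching in~\cite{GP}. These arguments extend to inferences of small arity~\cite{FHL,HP18}, but the reduction to arity two loses a factor exponential in the arity. It gives nothing once the arity reaches $n$.

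For $N_+$ cuts, a superpolynomial lower bound has been an open problem since~\cite{P99,GHP,D05}, even without branching. Exponential bounds are known for tree-like proofs~\cite{GHP,BPS,PS,GoP} and for inputs with exponentially many rows~\cite{CD}; see~\cite{REGR} for recent work on tree-like semantic systems. The interpolation method leads to circuits whose gates solve linear or semidefinite programs (see~\cite{P99,OP}), and it has not produced a bound for $N_+$. We solve this problem by working with the arity of the cuts instead.

\section{Main Results}

Table~\ref{tab} lists the families of cuts that motivate our theorems. The arity bounds are proved in Lemma~\ref{lem:helly}.

\begin{table}[htbp]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
Family of cuts & Arity at most & Earlier lower bounds & Corollary~\ref{cor:poly}\\
\hline
$N_+$ & $2(n+1)^2$ & tree-like proofs only & $2^{\Omega(n)}$\\
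Sherali--Adams, Lasserre, fixed degree $d\ge2$ & $d(n+1)^d$ & tree-like proofs only & $2^{\Omega(n)}$\\
All cuts from a basis cone & $n$ & none & $2^{\Omega(n)}$\\
All cuts from $s$ aggregated rows, $n\le s\le n^{O(1)}$ & $s(n+1)$ & none & $2^{\Omega(n)}$\\
\hline
\end{tabular}
\caption{Size of refutations of 0/1 programs with $n$ variables and polynomially many rows. The third column reports the superpolynomial bounds that we know of in the literature. The last column allows dag-like proofs and general branching.}\label{tab}
\end{table}

\paragraph{Random formulas and arbitrary cuts.} Let $F(n,\Delta)$ consist of $n2^\Delta$ independent random clauses, each with a uniformly chosen set of $\Delta$ variables and uniform signs. We take $n$ even for convenience.

\begin{theorem}\label{thm:random}
There is an absolute constant $\gamma>0$ with the following property. If $200\log n\le\Delta\le\gamma n$, then with probability $1-o(1)$ the formula $F(n,\Delta)$ is unsatisfiable, and every BC refutation of it whose cuts have arity at most $2^{\Delta/100}$ has size at least $2^{\gamma n}$.
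\end{theorem}

\begin{corollary}\label{cor:poly}
For every constant $c$ there are unsatisfiable CNF formulas with $n$ variables and $n^{O(1)}$ clauses for which every BC refutation with cuts of arity at most $n^c$ has size $2^{\Omega(n)}$. The same holds for degree-$d$ cuts, for every constant $d$. In particular, dag-like $\mathrm{LS}_+$ refutations of polynomial-size formulas can require $2^{\Omega(n)}$ lines.
\end{corollary}

Branching on all variables gives a refutation with fewer than $2^{n+1}$ nodes, so the exponent has the right order. The polynomial bounding the number of clauses must depend on $c$, since one cut that uses every row refutes any infeasible system.

\paragraph{Explicit formulas and cuts of fixed degree.} Let $q\ge2$, $t\ge 1$ and $H=q^{2t}$. The system $\PHP(q,t)$ has $H+1$ pigeons and $H$ holes, and a hole is a string $\sigma\in[q]^{2t}$. The variable $z_{i,u,a}$ says that digit $u$ of the hole of pigeon $i$ is $a$. The rows are the clauses
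\[
\sum_{a\in[q]}z_{i,u,a}\ge1\quad\text{for all } i,u,\qquad\quad
\sum_{u\in[2t]}(z_{i,u,\sigma_u}+z_{i',u,\sigma_u})\le4t-1\quad\text{for all } i<i',\ \sigma .
\]
Its encoding length is polynomial in $H$. For $q=2$, substituting $z_{i,u,2}=1-z_{i,u,1}$ gives the \emph{bit pigeonhole principle} with $H$ holes.

\begin{theorem}\label{thm:php}
Fix $d\ge1$. Let $t\ge216d$ and let $H$ be sufficiently large in terms of $d$. Every BC refutation of $\PHP(q,t)$ with degree-$d$ cuts has size at least $2^{H^{\delta}}$, where $\delta=1/(17(d+2))$. The same bound holds for the bit pigeonhole principle with $H=4^t$ holes.
\end{theorem}

For Chv\'atal--Gomory cuts, larger exponents are known for the bit pigeonhole principle~\cite{HP17,BW}. We have not optimized the constants.

\begin{corollary}\label{cor:hierarchy}
For every $d$ there are explicit systems whose degree-$864d$ relaxation is empty, while every BC refutation with degree-$d$ cuts has size $2^{N^{\Omega(1)}}$, where $N$ is the encoding length.
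\end{corollary}

Thus raising the degree by a constant factor can save exponentially many cuts and branchings.

\paragraph{The method and its sources.} Basu, Conforti, Di Summa and Jiang~\cite[Theorems 2.1 and 3.7]{BCDJ}, extending Dash~\cite{D05}, rotate every inequality of a proof on a face to obtain a proof on the whole convex set. This turns variable branching into cutting. We use the same operation on a finite set of test points, where the rotation is exact and raises the arity by at most one for every family of cuts. A general disjunction does not define faces, so we cut one of its sides into layers that do (Theorem~\ref{thm:flatten}). Recursing on the smaller subtree comes from Fleming et al.~\cite{FGI}, and binary search over thresholds from~\cite{GP}. Sharing one budget of bits among nested searches is modeled on succinct progress measures~\cite{JL}.

The resulting proof is analyzed by the bottleneck counting of Haken and Cook~\cite{HC}, in the form given by Sokolov~\cite{Sok} and applied to pigeonhole formulas by Beame and Whitmeyer~\cite{BW}. Lemma~\ref{lem:bottleneck} is their argument with the arity left as a parameter. The observation that makes it useful is that the arity only competes with the probability of violating one row. That probability can be an arbitrarily small inverse power of the dimension, whereas Helly's theorem bounds the arity by a fixed power. For Theorem~\ref{thm:php} we first lower the dimension by identifying variables along an expander, in the spirit of Razborov's hardness condensation~\cite{Raz}.

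\section{Proofs of main results}

\subsection{Preliminaries}

We use Helly's theorem in the following form. If finitely many convex subsets of an $e$-dimensional affine space have no common point, then some $e+1$ or fewer of them have no common point.

\begin{lemma}\label{lem:helly}
Let $P\subseteq\R^n$ be the polytope defined by $\I$.
\begin{enumerate}
\item[(a)] Suppose that the functions $x_1,\dots,x_n$ have at most $n_0$ distinct restrictions to $W\subseteq\{0,1\}^n$. Then every degree-$d$ cut has arity at most $d(n_0+1)^d$ on $W$.
\item[(b)] If convex sets $Q_1,\dots,Q_s$ cover $\{0,1\}^n$, every inequality valid for $P\cap(Q_1\cup\dots\cup Q_s)$ has arity at most $s(n+1)$.
\item[(c)] Given $s$ inequalities valid for $P$, every inequality valid for their common 0/1 solutions has arity at most $s(n+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The coordinates of $\Phi_d$ have at most $(n_0+1)^d$ distinct restrictions to $W$, and one of them is constant. So $\Phi_d(W)$ lies in an affine space of dimension less than $(n_0+1)^d$. For $\J\subseteq\I$ with $|\J|\le d$, put
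\[
K_\J=\conv\{\Phi_d(x): x\in W \text{ satisfies } \J \text{ and violates the cut}\}.
\]
A point common to all $K_\J$ would lie in $M_d(\I)$, and its projection would violate the cut. So there is no such point, and at most $(n_0+1)^d$ of the sets $K_\J$ already have empty intersection. Select the rows of the corresponding sets $\J$. No point of $W$ satisfies all of them and violates the cut.

(b) For each $i$, apply Helly's theorem to the sets $\{x\in Q_i: x \text{ satisfies } \ell \text{ and violates the cut}\}$, $\ell\in\I$. Collect the rows obtained.

(c) By the same argument with $Q_i=\R^n$, each of the $s$ inequalities follows from at most $n+1$ rows.
\end{proof}

Let $X,Y$ be disjoint, nonempty finite sets and put $Z=X\cup Y$. A \emph{test map} is a map $w:X\times Y\to\{0,1\}^n$ each of whose coordinates depends on only one of the two arguments. For an inequality $\ell$, let $V(\ell)$ be the set of pairs $(x,y)$ such that $w(x,y)$ violates $\ell$. For $h:Z\to\R$, put
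\[
U(h)=\{(x,y)\in X\times Y: h(x)<h(y)\},\qquad E(h)=\{(x,y)\in X\times Y: h(x)=h(y)\}.
\]
Sets of the form $U(h)$ are called \emph{triangles}, as in~\cite{Sok}. A linear function of $w(x,y)$ is a function of $x$ plus a function of $y$, so every $V(\ell)$ is a triangle. Every triangle equals $U(g)$ for an injective $g$: break ties by placing elements of $Y$ before elements of $X$.

Think of $U(h)$ as the points violating an inequality and of $E(h)$ as the face on which it is tight. The next lemma is the rotation of~\cite[Corollary 3.4]{BCDJ} in this setting.

\begin{lemma}\label{lem:rotation}
For $g,h:Z\to\R$ and all large $\lambda$, the function $g+\lambda h$ orders $Z$ lexicographically by $(h,g)$. In particular,
$U(g+\lambda h)=U(h)\cup(E(h)\cap U(g))$.
\end{lemma}

\begin{proof}
As $Z$ is finite, for large $\lambda$ we have $\lambda|h(z)-h(z')|>|g(z)-g(z')|$ whenever $h(z)\ne h(z')$.
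\end{proof}

\begin{definition}
A \emph{derivation} of length $L$ and \emph{fan-in} $\rho$ from a family of \emph{initial} subsets of $X\times Y$ is a sequence of triangles $T_1,\dots,T_L=X\times Y$. Each $T_i$ must be contained in a union of at most $\rho$ sets, each of which is initial or an earlier triangle.
\end{definition}

\begin{theorem}\label{thm:flatten}
Let $w$ be a test map. Suppose $\I$ has a BC refutation of size $S$ in which all cuts, including those at the leaves, have arity at most $r$ on the image of $w$. Put $b=\lceil\log|Z|\rceil$ and $D=\lfloor\log S\rfloor$. Then there is a derivation from $\{V(\ell):\ell\in\I\}$ of fan-in $r+1$ and length at most $S\binom{b+D}{D}$.
\end{theorem}

\begin{proof}
We build the derivation by appending triangles. Call a set \emph{available} if it is empty, initial, or already appended. In the following claim $b\ge1$ and $D\ge0$ are arbitrary integers.

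\begin{claim}
Let the subtree at $v$ have $s<2^{D+1}$ nodes, and let every level set of $h:Z\to\R$ have at most $2^b$ elements. Suppose that $U(h)$ is available and that, for each $\ell\in\I_v$, some available set contains $E(h)\cap V(\ell)$. Then we can append at most $s\binom{b+D}{D}$ triangles with fan-in $r+1$, the last of which is $U(h)\cup E(h)$.
\end{claim}

The theorem is the case where $v$ is the root and $h$ is constant. We prove the claim by induction on $s$.

\emph{Cutting nodes and leaves.} Let $\ell$ be the cut at $v$. By Lemma~\ref{lem:rotation}, $T=U(h)\cup(E(h)\cap V(\ell))$ is a triangle. The set $V(\ell)$ is covered by at most $r$ sets $V(\ell')$ with $\ell'\in\I_v$. Hence $T$ is covered by $U(h)$ and at most $r$ further available sets, and we append it. At a leaf, $V(\ell)=X\times Y$ and we are done. At a cutting node, the hypotheses now hold for the child with the same $h$, and we apply induction.

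\emph{Branching nodes.} Let the children $v_1,v_2$ add $\ell_1,\ell_2$, and let their subtrees have $s_1\le s_2$ nodes. Then $D\geq 1$, $s_1<2^D$ and $V(\ell_1)\cap V(\ell_2)=\emptyset$. Write $V(\ell_2)=U(g)$ with $g$ injective. Within each level set of $h$, number the elements $0,1,2,\dots$ in increasing order of $g$, and let $\iota(z)<2^b$ be the number given to $z$.

For $0\le j\le b$, let $h_j$ order $Z$ lexicographically by $(h,\lfloor\iota/2^j\rfloor)$. Its level sets have at most $2^j$ elements, and
\[
U(h_b)=U(h),\qquad U(h_0)=U(h)\cup(E(h)\cap V(\ell_2)).
\]
For $1\le j\le b$, let $\beta_j(z)$ be the binary digit of $\iota(z)$ of weight $2^{j-1}$. Put $\tau_j=\beta_j$ on $X$ and $\tau_j=\beta_j-1$ on $Y$, and let $h'_j$ order $Z$ lexicographically by $(h_j,\tau_j)$. For $(x,y)\in X\times Y$ we never have $\tau_j(x)<\tau_j(y)$, and equality holds exactly when $\beta_j(x)=0$ and $\beta_j(y)=1$. Therefore
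\begin{equation}\label{eq:layers}
U(h'_j)=U(h_j),\qquad U(h'_j)\cup E(h'_j)=U(h_{j-1}),\qquad E(h'_j)\subseteq E(h)\cap V(\ell_2).
\end{equation}

Take $j=b,b-1,\dots,1$ in turn, and assume that $U(h_j)$ is available, as it is for $j=b$. By~\eqref{eq:layers}, $E(h'_j)$ is contained in $E(h)$ and disjoint from $V(\ell_1)$. So the hypotheses of the claim hold for $v_1$ and $h'_j$, with parameters $j$ and $D-1$. By induction, $U(h_{j-1})$ becomes available.

At the end, $U(h_0)\supseteq E(h)\cap V(\ell_2)$ is available, and we apply induction to $v_2$ and $h$. The number of triangles appended is at most
\[
s_1\sum_{j=1}^b\binom{j+D-1}{D-1}+s_2\binom{b+D}{D}\le s\binom{b+D}{D}.\qedhere
\]
\end{proof}

We now bound the length of derivations from below. Let $\mu,\nu$ be measures on $X,Y$, each of total mass at least $1/2$. Consider a finite indexed family of rectangles $R_j=X_j\times Y_j\subseteq X\times Y$. For a set $J$ of indices, write $X_J=\bigcap_{j\in J}X_j$ and $Y_J=\bigcap_{j\in J}Y_j$, with $X_\emptyset=X$ and $Y_\emptyset=Y$.

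\begin{definition}\label{def:spread}
Let $k,K\ge1$ be integers and $p>0$. The family is \emph{$(k,K,p)$-spread} if $\mu(X_j),\nu(Y_j)\le p$ for all $j$, and each $J$ with $|J|<k$ can be assigned a \emph{closure} $\mathrm{cl}(J)\supseteq J$ so that:
\begin{enumerate}
\item[(i)] $|\mathrm{cl}(J)|\le K$, and $X_J\subseteq X_j$ and $Y_J\subseteq Y_j$ for all $j\in\mathrm{cl}(J)$;
\item[(ii)] if $J=\{j_1,\dots,j_k\}$ and $j_i\notin\mathrm{cl}(\{j_1,\dots,j_{i-1}\})$ for all $i$, then $\mu(X_J),\nu(Y_J)\le p^k$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:bottleneck}
Let the rectangles be $(k,K,p)$-spread with $Kp<1/4$, and let each nonempty initial set be contained in one of them. Then every derivation of fan-in $\rho$ has length greater than $\frac14(\rho Kp)^{-k}$.
\end{lemma}

\begin{proof}
A \emph{line} of $T\subseteq X\times Y$ is a set $T\cap(\{x\}\times Y)$ or $T\cap(X\times\{y\})$. Call it \emph{narrow} if at most $K$ of the rectangles cover it, and \emph{wide} otherwise.

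Let $T_1,\dots,T_L$ be a derivation. Start with $X^0=X$ and $Y^0=Y$. At step $i$, put $T=T_i\cap(X^{i-1}\times Y^{i-1})$. Obtain $X^i$ and $Y^i$ from $X^{i-1}$ and $Y^{i-1}$ by deleting every element whose line in $T$ is wide. From then on, all lines of $T_i$ restricted to the surviving pairs are narrow. Lines of initial sets are narrow as well. Consequently, at each step every line of $T$ can be covered by at most $\rho K$ rectangles.

Fix a step, write $T_i=U(h)$, and let $B$ be the set deleted from $X^{i-1}$. We show that $\mu(B)\le(\rho Kp)^k$. Suppose $|J|<k$ and $B\cap X_J\ne\emptyset$, and put
\[
Y'=Y^{i-1}\setminus\bigcup_{j\in\mathrm{cl}(J)}Y_j .
\]
Let $x\in B\cap X_J$. Its line is wide, so it contains a pair $(x,y)$ lying in no $R_j$ with $j\in\mathrm{cl}(J)$. By (i), $x$ belongs to all these $X_j$, and hence $y\in Y'$. In particular $Y'$ is nonempty. Choose $y^*\in Y'$ maximizing $h$; this choice does not depend on $x$. Then $h(x)<h(y)\le h(y^*)$, so $(x,y^*)\in T$.

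Cover the line of $y^*$ by at most $\rho K$ rectangles $R_j$, each of which meets it. These have $y^*\in Y_j$, and so $j\notin\mathrm{cl}(J)$. We have shown that $B\cap X_J$ is covered by at most $\rho K$ sets $X_{J\cup\{j\}}$ with $j\notin\mathrm{cl}(J)$. Start from $J=\emptyset$ and repeat this $k$ times. Then $B$ is covered by at most $(\rho K)^k$ sets $X_J$ to which (ii) applies, and the bound on $\mu(B)$ follows. The same bound holds for the set deleted from $Y^{i-1}$: exchange the two sides and minimize $h$.

Suppose now that $L(\rho Kp)^k\le1/4$. Then $\mu(X^L),\nu(Y^L)\ge1/4$. Pick $x\in X^L$. As $T_L=X\times Y$, the set $\{x\}\times Y^L$ is covered by at most $K$ rectangles. This gives $\nu(Y^L)\le Kp<1/4$, a contradiction.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
The expected number of satisfying assignments is $2^n(1-2^{-\Delta})^{n2^\Delta}\le(2/e)^n$, so the formula is unsatisfiable with probability $1-o(1)$. We will choose $\gamma\le2^{-82}$.

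\emph{The test map.} Split the variables into two equal halves. Call a clause \emph{balanced} if it has at least $\Delta/10$ variables in each half. From the assignments to the first half, discard each one that falsifies all first-half literals of some clause with fewer than $\Delta/10$ variables in the second half. Let $X$ be the set that remains, and define $Y$ symmetrically. Let $\mu,\nu$ give mass $2^{-n/2}$ to each element, and let $w(x,y)$ be the combined assignment. Only balanced clauses can be violated on $X\times Y$.

By Hoeffding's inequality for sampling without replacement~\cite{Hoe}, a clause has fewer than $\Delta/10$ variables in a given half with probability at most $e^{-2(0.4)^2\Delta}\le2^{-0.46\Delta}$. Such a clause discards at most a $2^{-0.9\Delta}$ fraction of the assignments to the other half. So the expected fraction discarded on each side is at most $n2^{-0.36\Delta}=o(1)$. By Markov's inequality, $\mu(X),\nu(Y)\ge1/2$ with probability $1-o(1)$.

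\emph{Spread.} Put $k=\lfloor2^{-81}n/\Delta\rfloor$, so that $k\ge2^{-82}n/\Delta$. Fix a set $J$ of $v\le k$ clause indices and reveal the $\Delta v$ variable occurrences of these clauses one at a time. Each one repeats an earlier variable with conditional probability at most $\Delta k/(n-\Delta)\le2^{-80}$. The probability of at least $\Delta v/20$ repeats is therefore at most $2^{\Delta v}2^{-4\Delta v}$. There are at most $(n2^\Delta)^v\le2^{2\Delta v}$ choices of $J$, and $\sum_{v\ge1}2^{-\Delta v}=o(1)$. So with probability $1-o(1)$, every such $J$ has fewer than $\Delta v/20$ repeats. In that event, any $v\le k$ balanced clauses contain at least $\Delta v/20$ distinct variables in each half.

A balanced clause $j$ is violated on a rectangle $X_j\times Y_j$. Membership in $X_J$ or $Y_J$ fixes every variable of the corresponding half that occurs in a clause of $J$. Hence these rectangles are $(k,k,p)$-spread with $p=2^{-\Delta/20}$ and $\mathrm{cl}(J)=J$.

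\emph{Conclusion.} Put $\rho=\lfloor2^{\Delta/100}\rfloor+1$. Since $k\le n\le2^{\Delta/200}$, we have $\rho kp\le2^{-\Delta/50}<1/4$. By Lemma~\ref{lem:bottleneck}, every derivation of fan-in $\rho$ has length greater than $\frac14 2^{\kappa n}$, where $\kappa=2^{-82}/50$.

Suppose there is a refutation of size $S<2^{\gamma n}$. In Theorem~\ref{thm:flatten} we have $b\le n$ and $D\le\gamma n$, so $\binom{b+D}{D}\le(2e/\gamma)^{\gamma n}$. We obtain a derivation of fan-in $\rho$ and length at most $(4e/\gamma)^{\gamma n}$. For large $n$ this is a contradiction if $\gamma$ is chosen with $\gamma\log(4e/\gamma)\le\kappa/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
Assume $c\ge2$ and take $\Delta=\lceil100c\log n\rceil$. The formula has $O(n^{100c+1})$ clauses and $2^{\Delta/100}\ge n^c$. For degree-$d$ cuts, use Lemma~\ref{lem:helly}(a) with $W=\{0,1\}^n$ and take $c=d+1$.

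In $\mathrm{LS}_+$~\cite{GHP}, the lines are inequalities $f\ge0$ of degree at most two. The axioms are the input rows, $\pm(x_i^2-x_i)\ge0$, and squares of affine functions. One may multiply a linear line by $x_i$ or $1-x_i$, and take nonnegative combinations of lines. Thus every line is a nonnegative combination of axioms and of products of earlier linear lines with $x_i$ or $1-x_i$. By Example~\ref{ex:LS}, each linear line is a degree-$2$ cut for the input rows and the earlier linear lines. So the linear lines of an $\mathrm{LS}_+$ refutation form a cutting plane proof with degree-$2$ cuts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:php}]
Put
\[
Q=q^t=\sqrt H,\qquad k=\lfloor Q^{1/(8(d+2))}\rfloor,\qquad m=2k(4q)^8 .
\]

\emph{An expander.} There are maps $s_1,\dots,s_t:[H+1]\to[m]$ such that
\begin{equation}\label{eq:expander}
\sum_{u=1}^t|s_u(A)|\ge\tfrac34\,t|A|\qquad\text{for all } A\subseteq[H+1] \text{ with } |A|\le2k .
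\end{equation}
Indeed, choose all values independently and uniformly, and fix $A$ of size $v\le2k$. Reveal the $tv$ values $s_u(i)$, $i\in A$, one at a time. Each repeats an earlier value of the same map with conditional probability at most $v/m\le(4q)^{-8}$. So $A$ violates~\eqref{eq:expander} with probability at most $2^{tv}(4q)^{-2tv}=(8q^2)^{-tv}$. There are at most $(2q^{2t})^v$ sets of size $v$, and $\sum_{v\ge1}(2\cdot8^{-t})^v<1$.

\emph{The test map.} Let $X$ and $Y$ be disjoint copies of $[q]^{[t]\times[m]}$, with uniform probability measures. The pair $(x,y)$ sends pigeon $i$ to the hole
\[
\bigl(x(1,s_1(i)),\dots,x(t,s_t(i)),\ y(1,s_1(i)),\dots,y(t,s_t(i))\bigr).
\]
Let $w(x,y)$ be the 0/1 vector that encodes this assignment, in either formulation of the principle. Every coordinate of $w$ records whether one entry of $x$ or of $y$ has a given value. So $w$ is a test map, and its coordinates include at most $n_0=2tmq=tk(4q)^9$ distinct functions. By Lemma~\ref{lem:helly}(a), every degree-$d$ cut has arity at most $r=d(n_0+1)^d$ on the image of $w$.

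\emph{Spread.} For a pair $j=\{i,i'\}$ of pigeons, let $X_j$ be the set of $x$ that give $i$ and $i'$ the same first $t$ digits. Define $Y_j$ in the same way for the last $t$ digits. The only rows that $w(x,y)$ can violate are the collision rows, and those for the pair $j$ are violated only inside $X_j\times Y_j$.

View a set $J$ of pairs as a graph, and let $\mathrm{cl}(J)$ consist of the pairs joined by a path in $J$. If $|J|<k$, then $|\mathrm{cl}(J)|\le\binom{|J|+1}{2}\le k^2$. Since equality is transitive, condition (i) of Definition~\ref{def:spread} holds with $K=k^2$. The sets $J$ in condition (ii) are forests.

Let $J$ be a forest with at most $k$ edges, and let $A$ be the set of their endpoints. Then $|A|\le2|J|$, and $J$ has $|A|-|J|$ components. Its image under $s_u$ has $|s_u(A)|$ vertices and at most $|A|-|J|$ components. Membership in $X_J$ requires $x(u,\cdot)$ to be constant on each component of this image. These events are independent for different $u$, so $\mu(X_J)\le q^{-\theta}$, where by~\eqref{eq:expander}
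\[
\theta=\sum_{u=1}^t\bigl(|s_u(A)|-|A|+|J|\bigr)\ge t|J|-\tfrac14t|A|\ge\tfrac12t|J| .
\]
The same bound holds for $\nu(Y_J)$. The rectangles are therefore $(k,k^2,Q^{-1/2})$-spread.

\emph{Conclusion.} We have $t\le\log Q$ and $(4q)^9\le q^{27}=Q^{27/t}$, so $n_0+1\le2kQ^{27/t}\log Q$. Also $Q^{27d/t}\le Q^{1/8}$ and $k^{d+2}\le Q^{1/8}$. With $\rho=r+1$ and $Q$ large, this gives
\begin{equation}\label{eq:base}
\rho\,k^2Q^{-1/2}\le2d(2\log Q)^d\,Q^{-1/4}\le Q^{-1/8}<1/4 .
\end{equation}
By Lemma~\ref{lem:bottleneck}, every derivation of fan-in $\rho$ has length greater than $\frac14Q^{k/8}$.

In Theorem~\ref{thm:flatten} we have $b\le m\log Q+2$ and $m\le2kq^{24}\le2Q^{1/24+1/9}$, so $b+1\le Q$ for large $Q$. A refutation of size $S$ thus gives a derivation of length at most $S(b+1)^D\le Q^{2\log S}$. It follows that $\log S\ge k/16-1/2$. Since $k=\lfloor H^{1/(16(d+2))}\rfloor$, this exceeds $H^\delta$ for large $H$.
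\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hierarchy}]
Take $\PHP(q,t)$ with $t=216d$ and $q\to\infty$. The lower bound is Theorem~\ref{thm:php}. Put $\pi_{i,\sigma}=\prod_uz_{i,u,\sigma_u}$. Each of the polynomials
\[
\sum_\sigma\pi_{i,\sigma}-1=\prod_u\Bigl(\sum_az_{i,u,a}\Bigr)-1,\qquad
\Bigl(1-\sum_i\pi_{i,\sigma}\Bigr)^2,\qquad
-2\pi_{i,\sigma}\pi_{i',\sigma}\quad(i<i')
\]
has degree at most $4t$. They are nonnegative on the 0/1 points satisfying $2t$ rows, no rows, and one row, respectively. Modulo the identities $z^2=z$, the sum of all these polynomials is $H-(H+1)=-1$. By Example~\ref{ex:LS}, the degree-$4t$ relaxation is empty.
\end{proof}

\subsection{Some additional remarks}

\begin{remark}
The hard formulas in Theorem~\ref{thm:php} can be given constant width. Fix $t=216d$. Replace each clause $\bigvee_az_{i,u,a}$ by the standard chain of clauses of width at most three, with new variables saying that digit $u$ of pigeon $i$ is at most $a$. Extend the test map according to this meaning. No chain clause is violated, and $n_0$ at most doubles, which only changes a constant in~\eqref{eq:base}. The bound therefore holds for explicit CNF formulas of width $864d$.
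\end{remark}

\begin{remark}
Definition~\ref{def:degree} allows $d$ rows to be used together. Our bounds for $\mathrm{LS}_+$ therefore persist if any two linear lines may be multiplied. They also persist if all valid inequalities of the Boolean quadric polytope are added as axioms.
\end{remark}

\section{Future avenues of research}

Our proofs keep only linear inequalities from one cut to the next. They do not apply to systems that multiply nonlinear lines again, such as $\mathrm{LS}^d$ with $d\ge3$~\cite{GHP}, because the points violating a quadratic inequality need not form a triangle. Extending Lemma~\ref{lem:bottleneck} to such sets would require a new idea.

The hard instances here have rows with many variables, even when that number is a constant. We do not know whether $N_+$ cuts need exponential size on 3-CNF formulas or on the edge formulation of the stable set problem. Since Lemma~\ref{lem:bottleneck} needs each row to be violated with probability far below the reciprocal of the arity, these cases probably call for more information about $N_+$ than its arity.

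Finally, Corollary~\ref{cor:hierarchy} separates degree $d$ from degree $864d$. It would be interesting to know whether degree $d+1$ is already exponentially stronger than degree $d$.

\end{document}
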